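\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mbf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Conf}{\operatorname{Conf}}

\title{Paley graphs beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the squares in a finite field of odd order $q$ have VC-dimension at least
\[\log_2q-\log_2\log_2q-O(1),\]
which proves a conjecture of McDonald, Sahay, and Wyman. We also show that the Paley graph of order $q$ contains every graph on $(3/5-o(1))\log_2q$ vertices as an induced subgraph, improving the classical constant $1/2$. Both proofs adapt the effective quasirandomness method that Sah developed for Ramsey numbers.
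\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}
Let $q$ be an odd prime power and let $\chi$ be the quadratic character of $\mb{F}_q$. Joining $x$ to $y$ whenever $\chi(x-y)=1$ gives the \emph{Paley graph} if $q\equiv1\pmod4$ and the \emph{Paley tournament} otherwise. These are standard examples of quasirandom objects, and it is natural to ask how large a pattern they are guaranteed to contain. All logarithms in this paper are to base $2$.

Graham and Spencer \cite{GS71} used Weil's bound to show that the Paley tournament realizes every adjacency pattern to every set of $(1/2-o(1))\log q$ vertices. Bollob\'as and Thomason \cite{BT81} and Blass, Exoo, and Harary \cite{BEH81} proved the same for the Paley graph. It follows that the Paley graph contains every graph on
\begin{equation}\label{eq:classical}
(1/2-o(1))\log q
\end{equation}
vertices as an induced subgraph.

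The same constant governs a question of McDonald, Sahay, and Wyman \cite{MSW25}. Let $S$ be the set of squares in $\mb{F}_q$ (it will not matter whether $0\in S$). A set $A\subseteq\mb{F}_q$ is \emph{shattered} if each of its subsets has the form $A\cap(y+S)$, and the \emph{VC-dimension} of $S$ is the largest size of a shattered set. There are only $q$ translates, so the VC-dimension is at most $\log q$. McDonald, Sahay, and Wyman proved that it is at least \eqref{eq:classical}, and conjectured that it is $(1+o(1))\log q$. To our knowledge, the constant $1/2$ has not been improved in either problem.

We prove their conjecture.
\begin{theorem}\label{thm:vc}
For sufficiently large $q$, the VC-dimension of the squares in $\mb{F}_q$ lies between $\log q-\log\log q-12$ and $\log q$.
\end{theorem}
The lower bound is a consequence of the next result, which determines up to an additive constant the size at which a typical set stops being shattered.
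\begin{theorem}\label{thm:typical}
Let $A$ be a uniformly random $t$-element subset of $\mb{F}_q$, where $t\ge1$.
\begin{enumerate}
\item If $t\le\log q-\log\log q-11$, then $A$ is shattered with probability $1-O(q^{-1/4})$.
\item If $t\ge\log q-\log\log q+6$, then $A$ is shattered with probability $o(1)$.
\end{enumerate}
\end{theorem}
We also improve \eqref{eq:classical} for induced subgraphs, with an asymptotic count.
\begin{theorem}\label{thm:induced}
There is an absolute constant $C$ such that the following holds for sufficiently large $q$. Let $1\le v\le\frac35\log q-C\log\log q$, and let $\sigma_{ij}\in\{\pm1\}$ for $1\le i<j\le v$. Then the number of $\mbf{x}\in\mb{F}_q^v$ satisfying $\chi(x_i-x_j)=\sigma_{ij}$ for all $i<j$ is
\[\big(1+O(1/\log q)\big)2^{-\binom v2}q^v.\]
In particular, the Paley graph (or tournament) contains an induced copy of every graph (or tournament) on $v$ vertices.
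\end{theorem}
\begin{corollary}\label{cor:clique}
For sufficiently large $q\equiv1\pmod4$, the Paley graph has a clique of size at least $0.68\log q$.
\end{corollary}
Unlike Theorem~\ref{thm:vc}, these last two results are unlikely to be sharp. For a random graph the corresponding constant is $2$.

\subsection{The square-root barrier}\label{sub:barrier}
The classical argument is short. Given distinct $a_1,\ldots,a_t$ and signs $\sigma_1,\ldots,\sigma_t$, expand
\[2^{-t}\sum_{y\in\mb{F}_q}\prod_{i=1}^t\big(1+\sigma_i\chi(a_i-y)\big)\]
and apply Weil's bound to each nontrivial term. This shows that $2^{-t}q+O(t\sqrt q)$ elements $y$ have the prescribed pattern. The estimate says nothing once $2^t$ exceeds $\sqrt q$.

Only one variable, namely $y$, supplies cancellation here. In the problems above we are also free to average over the $a_i$, so we may hope for a saving from each of many variables at once. The difficulty is that the number of terms grows too, to $2^{\binom v2}$ in the case of Theorem~\ref{thm:induced}.

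\subsection{Other results on Paley graphs}\label{sub:other}
Cohen \cite{Coh88} recorded the lower bound \eqref{eq:classical} for the clique number. One can do better by building a clique with Weil's bound and then applying the Erd\H{o}s--Szekeres bound \cite{ES35} inside its common neighborhood. This observation, which we know as due to Alon and Solymosi, gives about $0.629\log q$, and we use the same device for Corollary~\ref{cor:clique}. The exponential improvement of Campos, Griffiths, Morris, and Sahasrabudhe \cite{CGMS23} for Ramsey numbers would raise both constants slightly.

Special values of $q$ can have much larger cliques. A subfield gives one of size $\sqrt q$ when $q$ is a square, and Graham and Ringrose \cite{GR90} found infinitely many primes with clique number $\Omega(\log q\log\log\log q)$. We do not consider upper bounds, for which see \cite{HP21}. The VC-dimension of a random subset of a group was determined asymptotically by Rodgers and Sahay \cite{RS25}.

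\subsection{Effective quasirandomness}\label{sub:quasirandomness}
Our starting point is Sah's work \cite{Sah23} on diagonal Ramsey numbers, which builds on that of Conlon \cite{Con09}. Both authors count large cliques by expanding in the signed densities $t_H$ of all subgraphs $H$. Conlon bounds $t_H$ locally, using one vertex of $H$. Sah bounds it globally: he splits the vertices of $H$ into two parts, removes the edges inside the parts by Cauchy--Schwarz, and obtains a saving that is exponential in the number of vertices. This allows the sum over $H$ to converge for much larger cliques.

We cannot quote his counting theorem, which reaches only $O(\sqrt{\log q})$ vertices in a host of order $q$, because tuples with repeated vertices limit the saving. We therefore work with injective densities and finish his argument with Weil's bound. This gives $|t_H|\le q^{-\Omega(u)}$ for every graph $H$ with $u=O(\log q)$ vertices, none isolated. Combining Cauchy--Schwarz with Weil's bound is a familiar treatment of bilinear character sums.

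Theorem~\ref{thm:typical} needs only the bipartite case. We compute high moments, in the spirit of Davenport and Erd\H{o}s \cite{DE52}, and compare them with those of a binomial variable, as is usual under limited independence \cite{SSS95}.

For Theorem~\ref{thm:induced} the global bound is not enough by itself, and we pair it with a second estimate. By Deligne's theorem, $t_H$ can be large only if a certain local system on configuration space has cohomology in low degree. We show that few graphs $H$ have this property. The general plan of controlling point counts through the cohomology of braid groups follows Ellenberg, Venkatesh, and Westerland \cite{EVW16}.

\subsection{Notation}\label{sub:notation}
Throughout, $q$ is sufficiently large and $L=\log q$. Implicit constants are absolute, and $o(1)$ refers to $q\to\infty$. We put $[u]=\{1,\ldots,u\}$ and identify a graph on $[u]$ with its set of edges. For a field $K$, let $\Conf_u(K)$ be the set of tuples in $K^u$ with distinct coordinates.

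\subsection{Outline}\label{sub:outline}
Section~\ref{sec:sums} defines the signed densities and states the results of Weil and Deligne that we use. Section~\ref{sec:effective} proves the global bounds and sums them over all graphs. Section~\ref{sec:patterns} deduces the main theorems. The proof of Theorem~\ref{thm:typical} uses no cohomology, and depends on Section~\ref{sec:effective} only through Proposition~\ref{prop:independent}.

\section{Character sums}\label{sec:sums}
For a graph $H$ on $[u]$, define the \emph{signed density}
\[t_H=\mb{E}_{\mbf{x}\in\Conf_u(\mb{F}_q)}\prod_{ij\in H,\ i<j}\chi(x_i-x_j).\]
Relabeling the vertices changes at most the sign of $t_H$, and deleting isolated vertices does not change it. We will always have $u\le2L$, so that $|\Conf_u(\mb{F}_q)|\ge q^u/2$.

\begin{theorem}[Weil \cite{Wei48}]\label{thm:weil}
If $g\in\mb{F}_q[y]$ has degree $d$ and has a simple root, then
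\[\bigg|\sum_{y\in\mb{F}_q}\chi(g(y))\bigg|\le(d-1)\sqrt q.\]
\end{theorem}

We next recall the analogue in several variables. The space $\Conf_u(\mb{C})$ is aspherical, and its fundamental group is the pure braid group $P_u$ \cite{FN62}. For $i<j$, let $w_{ij}\colon P_u\to\mb{Z}/2\mb{Z}$ be the parity of the winding number of $x_i-x_j$ around $0$. Let $\mc{L}_H$ be the one-dimensional complex representation $\prod_{ij\in H}(-1)^{w_{ij}}$ of $P_u$, and set
\[b_i(H)=\dim\mathrm{H}^i(P_u,\mc{L}_H).\]
These numbers do not depend on the labeling of $H$.

\begin{theorem}[Consequence of Deligne \cite{Del80}]\label{thm:deligne}
If $H$ is a graph on $[u]$ with $2\le u\le2L$, then
\[|t_H|\le2\sum_{i=0}^ub_i(H)q^{-i/2}.\]
\end{theorem}
\begin{proof}
View $U=\Conf_u$ as a smooth affine scheme of relative dimension $u$ over $\mb{Z}[1/2]$. Let $\mc{K}$ be the rank one $2$-adic sheaf attached to the double cover $z^2=\prod_{ij\in H,\,i<j}(x_i-x_j)$. It is lisse, self-dual, and pure of weight $0$, and its trace function on $U(\mb{F}_q)$ is the product defining $t_H$. By the trace formula and \cite[Th\'eor\`eme~3.3.1]{Del80},
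\[|U(\mb{F}_q)|\cdot|t_H|\le\sum_jq^{j/2}\dim\mathrm{H}^j_c(U_{\overline{\mb{F}}_q},\mc{K}).\]

We have $U\cong\mb{A}^1\times\mb{G}_m\times M_{0,u+1}$. Thus $U$ is the complement of a relative normal crossings divisor in the smooth proper scheme $\mb{P}^1\times\mb{P}^1\times\overline{M}_{0,u+1}$ \cite{Knu83}. The sheaf $\mc{K}$ has monodromy of order at most $2$, so it is tame. In this situation the dimensions of $\mathrm{H}^j_c$ are the same on all geometric fibers (see \cite[Section~4.7]{Kat80}, and \cite[Section~7]{EVW16} for a similar application).

On the complex fiber, comparison with singular cohomology and Poincar\'e duality show that $\mathrm{H}^{2u-i}_c$ has dimension $b_i(H)$. This vanishes for $i>u$ since $U$ is affine. Dividing by $|U(\mb{F}_q)|\ge q^u/2$ gives the claim.
\end{proof}

\section{Effective Quasirandomness}\label{sec:effective}
We first bound each signed density. We then show that most graphs obey a stronger bound, and combine the two estimates.

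\subsection{Global bounds on signed densities}\label{sub:global}
The following lemma accounts for sampling without replacement.
\begin{lemma}\label{lem:injective}
Let $|\Omega|=n\ge4s^2$, and let $f_1,\ldots,f_s\colon\Omega\to[-1,1]$ satisfy $|\mb{E}f_j|\le\varepsilon$, where $\varepsilon\ge s/\sqrt n$. If $y_1,\ldots,y_s$ are uniformly random distinct elements of $\Omega$, then
\[\bigg|\mb{E}\prod_{j=1}^sf_j(y_j)\bigg|\le2(s+1)\varepsilon^s.\]
\end{lemma}
\begin{proof}
The indicator that the $y_j$ are distinct is the determinant of the matrix $(\mbf{1}_{y_i=y_j})$. Expand it over permutations of $[s]$. A permutation moving $k$ points has at most $k/2$ nontrivial cycles, so it contributes at most $(\varepsilon n)^{s-k}n^{k/2}$ in absolute value to the sum over $\Omega^s$. There are at most $s^k$ such permutations. The sum over distinct tuples is therefore at most
\[n^s\sum_{k=0}^s\varepsilon^{s-k}(s/\sqrt n)^k\le(s+1)\varepsilon^sn^s\]
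in absolute value, and there are at least $n^s/2$ distinct tuples.
\end{proof}

Our first bound gains a factor from every vertex of an independent set.
\begin{proposition}\label{prop:independent}
If $H$ has $u\le2L$ vertices and contains an independent set of $s$ non-isolated vertices, then
\[|t_H|\le(12u/\sqrt q)^s.\]
\end{proposition}
\begin{proof}
We may assume $s\ge1$. Condition on the values at the other vertices, and let $\Omega$ be the set of unused elements of $\mb{F}_q$. Each vertex $j$ of the independent set contributes a factor $f_j(y)=\pm\chi(g_j(y))$, where $g_j$ is a nonempty product of fewer than $u$ distinct monic linear polynomials. By Theorem~\ref{thm:weil}, the average of $f_j$ over $\Omega$ has absolute value at most
\[\frac{u\sqrt q+u}{q-u}\le\frac{3u}{\sqrt q}.\]
Apply Lemma~\ref{lem:injective} with $\varepsilon=3u/\sqrt q$, and note that $2(s+1)\le4^s$.
\end{proof}

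A dense graph may have no large independent set. As in \cite[Section~3]{Sah23}, we create one by using Cauchy--Schwarz to discard the edges inside a set of vertices.
\begin{proposition}\label{prop:paths}
If $H$ has $u\le2L$ vertices and contains $p$ vertex-disjoint paths with two edges (not necessarily induced), then
\[|t_H|\le(12u/\sqrt q)^p.\]
\end{proposition}
\begin{proof}
We may assume $p\ge1$. Condition on the values at the vertices outside the paths. Let $\mbf{x}\in\mb{F}_q^p$ and $\mbf{y}\in\mb{F}_q^{2p}$ be independent and uniform, representing the values at the centers and at the ends of the paths. With probability at least $1/2$, they complete the given values to a tuple with distinct coordinates. For an end $b$, let $N(b)$ be the set of centers adjacent to $b$ in $H$, and define
\[K_b(\mbf{x},y)=\mbf{1}_{y\notin\{x_1,\ldots,x_p\}}\cdot\chi\bigg(\prod_{a\in N(b)}(y-x_a)\bigg).\]
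Every remaining edge and distinctness condition involves at most one of $\mbf{x}$ and $\mbf{y}$. Hence the conditional average has absolute value at most $2|\Lambda|$, where
\[\Lambda=\mb{E}_{\mbf{x},\mbf{y}}\bigg[\alpha(\mbf{x})\beta(\mbf{y})\prod_bK_b(\mbf{x},y_b)\bigg]\]
for some $\alpha,\beta$ with values in $[-1,1]$, and $\alpha$ vanishes outside $\Conf_p(\mb{F}_q)$. By Cauchy--Schwarz in $\mbf{y}$,
\[\Lambda^2\le\mb{E}_{\mbf{x},\mbf{x}'}\bigg[\alpha(\mbf{x})\alpha(\mbf{x}')\prod_b\mb{E}_y\big[K_b(\mbf{x},y)K_b(\mbf{x}',y)\big]\bigg].\]

Suppose that $\mbf{x},\mbf{x}'\in\Conf_p(\mb{F}_q)$ and that $x_a'\notin\{x_1,\ldots,x_p\}$. If $b$ is either end of the path centered at $a$, then $x_a'$ is a simple root of $\prod_{c\in N(b)}(y-x_c)(y-x_c')$. By Theorem~\ref{thm:weil}, the factor indexed by $b$ has absolute value at most $(2p\sqrt q+2p)/q\le3p/\sqrt q$. Thus each such center $a$ gains a factor of $9p^2/q$. Given $\mbf{x}$, the events $x_a'\in\{x_1,\ldots,x_p\}$ are independent, each with probability at most $p/q$. It follows that
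\[\Lambda^2\le\bigg(\frac{9p^2}{q}+\frac pq\bigg)^p\le\bigg(\frac{10p^2}{q}\bigg)^p,\]
which gives the result.
\end{proof}

\subsection{Graphs with cohomology in low degree}\label{sub:betti}
We bound the Betti numbers in total over a family of graphs, rather than one graph at a time.
\begin{proposition}\label{prop:betti}
Let $H_0$ and $E$ be disjoint sets of pairs in $[u]$, and let $d_j$ be the number of $k<j$ with $kj\in E$. Then for every $i\ge0$,
\[\sum_{H'\subseteq E}b_i(H_0\cup H')\le\sum_{J\subseteq[u],\ |J|=i}\ \prod_{j\in J}j2^{d_j}.\]
\end{proposition}
\begin{proof}
Forgetting the last point gives a surjection $P_j\to P_{j-1}$. Its kernel $F_{j-1}$ is freely generated by loops of the $j$th point around the other $j-1$ points \cite{FN62}. The map $(w_{1j},\ldots,w_{j-1,j})$ sends $F_{j-1}$ onto $(\mb{Z}/2\mb{Z})^{j-1}$, and the remaining $w_{k\ell}$ factor through $P_{j-1}$.

Let $G_j\le P_j$ be the common kernel of the $w_{k\ell}$ with $k\ell\in E$ and $k,\ell\le j$. By the previous paragraph, $P_u/G_u\cong(\mb{Z}/2\mb{Z})^E$, and there are exact sequences
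\[1\longrightarrow N_j\longrightarrow G_j\longrightarrow G_{j-1}\longrightarrow1\]
in which $N_j$ has index $2^{d_j}$ in $F_{j-1}$. In particular, $N_j$ is free of rank at most $j2^{d_j}$.

We claim that for every finite-dimensional representation $V$ of $G_j$,
\begin{equation}\label{eq:poincare}
\sum_i\dim\mathrm{H}^i(G_j,V)z^i\le\dim V\cdot\prod_{k=1}^j(1+k2^{d_k}z)
\end{equation}
coefficient by coefficient. This is clear for the trivial group $G_1$. For $j>1$, the spaces $\mathrm{H}^0(N_j,V)$ and $\mathrm{H}^1(N_j,V)$ have dimension at most $\dim V$ and $j2^{d_j}\dim V$, and the higher cohomology of $N_j$ vanishes. The Hochschild--Serre spectral sequence gives
\[\dim\mathrm{H}^i(G_j,V)\le\dim\mathrm{H}^i\big(G_{j-1},\mathrm{H}^0(N_j,V)\big)+\dim\mathrm{H}^{i-1}\big(G_{j-1},\mathrm{H}^1(N_j,V)\big),\]
and \eqref{eq:poincare} follows by induction.

The characters of $P_u/G_u$ are exactly the $\mc{L}_{H'}$ with $H'\subseteq E$. By Shapiro's lemma,
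\[\mathrm{H}^i(G_u,\mc{L}_{H_0})\cong\bigoplus_{H'\subseteq E}\mathrm{H}^i(P_u,\mc{L}_{H_0\cup H'}).\]
Taking $V=\mc{L}_{H_0}$ in \eqref{eq:poincare} completes the proof.
\end{proof}

\subsection{Summing over all graphs}\label{sub:sum}
We use the global bounds for the few graphs that have cohomology in low degree, and Theorem~\ref{thm:deligne} for the others.
\begin{theorem}\label{thm:sum}
There is an absolute constant $C_1$ such that, if $u\ge2$ and $\lambda=2^{5u/6}q^{-1/2}\le1$, then
\[\sum_H|t_H|\le u^{C_1u}\lambda^{u/5},\]
where the sum is over all graphs on $[u]$ with no isolated vertices.
\end{theorem}
\begin{proof}
For each $H$, fix a largest collection of vertex-disjoint paths with two edges. Let $p$ be the number of paths, let $X$ be the set of their $3p$ vertices, and let $I=[u]\setminus X$. By maximality, $H[I]$ has maximum degree at most $1$.

Let $Y\subseteq X$ consist of the vertices with at least four neighbors in $I$. If one path had two vertices in $Y$, we could replace it by two disjoint paths centered at those vertices. Hence $|Y|\le p$. Let $H_0$ be the set of edges that meet $I$ and avoid $Y$. Then $|H_0|\le|I|/2+3|X|\le3u$, so there are only $u^{O(u)}$ possible triples $(X,Y,H_0)$.

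Fix one triple, and let $\mc{H}$ be the set of graphs assigned to it. It suffices to prove that $\sum_{H\in\mc{H}}|t_H|\le u^{O(u)}\lambda^{u/5}$. Set
\[w=\max\big(p,\lceil|I|/2\rceil\big),\]
so that $u=3p+|I|\le5w$. Every $H\in\mc{H}$ has an independent set of size $\lceil|I|/2\rceil$ inside $I$. Propositions~\ref{prop:independent} and~\ref{prop:paths} therefore give
\begin{equation}\label{eq:pointwise}
|t_H|\le(12u/\sqrt q)^w\qquad\text{for all }H\in\mc{H}.
\end{equation}

Relabel so that $X=[3p]$, and let $E$ consist of all pairs inside $X$ and all pairs between $Y$ and $I$. Each $H\in\mc{H}$ has the form $H_0\cup H'$ with $H'\subseteq E$. In the notation of Proposition~\ref{prop:betti}, we have $d_j=j-1$ for $j\le3p$ and $d_j\le p$ for $j>3p$. The $p$ values $d_{2p+1},\ldots,d_{3p}$ have sum at most $5p^2/2$, and every other $d_j$ is at most $2p$. Thus any $i$ of the $d_j$ have sum at most $(5p/2)\max(i,p)$. Since $p\le u/3$ and $p\le w$, we obtain
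\begin{equation}\label{eq:betti-total}
\sum_{H\in\mc{H}}b_i(H)\le(2u)^u\,2^{(5u/6)\max(i,w)}.
\end{equation}

By \eqref{eq:betti-total}, at most $u(2u)^u2^{5uw/6}$ graphs in $\mc{H}$ have $b_i(H)\ne0$ for some $i<w$. By \eqref{eq:pointwise}, these graphs contribute at most
\[u(2u)^u(12u)^w\lambda^w.\]
By Theorem~\ref{thm:deligne} and \eqref{eq:betti-total}, the remaining graphs contribute at most
\[2\sum_{i=w}^uq^{-i/2}\sum_{H\in\mc{H}}b_i(H)\le2(2u)^u\sum_{i=w}^u\lambda^i.\]
As $\lambda\le1$ and $u/5\le w\le u$, both quantities are at most $u^{O(u)}\lambda^{u/5}$.
\end{proof}
\begin{remark}
The worst case is $p=i=u/3$, where we allow about $2^{5u^2/18}$ graphs with $|t_H|$ about $q^{-u/6}$. This is the source of the constant $3/5$. Without the global bounds, the term $i=1$ of Proposition~\ref{prop:betti} would leave an error of about $2^uq^{-1/2}$, and we would recover only \eqref{eq:classical}.
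\end{remark}

\section{Patterns in Paley graphs}\label{sec:patterns}

\subsection{Shattered sets}\label{sub:shattered}
Let $1\le t\le L$, let $\mbf{a}\in\Conf_t(\mb{F}_q)$ be uniformly random, and let $A=\{a_1,\ldots,a_t\}$. The \emph{pattern} of $y\notin A$ is the vector $(\chi(a_i-y))_{i\in[t]}\in\{\pm1\}^t$, which records the set $A\cap(y+S)$. Put
\[n=q-t,\qquad\mu=2^{-t}n,\qquad m=\lfloor L/8\rfloor,\qquad\theta=q^{-1/5}.\]
For a nonempty set $\Sigma\subseteq\{\pm1\}^t$, let $M_\Sigma$ be the number of $y\notin A$ whose pattern lies in $\Sigma$. For $y\notin A$, define
\[\xi_y=\frac{2^t}{|\Sigma|}\mbf{1}_{\text{the pattern of }y\text{ is in }\Sigma}-1.\]
Let $\eta_k=\mb{E}[\xi_{y_1}\cdots\xi_{y_k}]$, where $(\mbf{a},\mbf{y})$ is uniform in $\Conf_{t+k}(\mb{F}_q)$.

A local bound on signed densities would show that $\eta_k$ is polynomially small. We need the global bound because it makes $\eta_k$ decay exponentially in $k$.
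\begin{lemma}\label{lem:correlation}
For every nonempty $\Sigma$ and $0\le k\le2m$, we have $|\eta_k|\le\theta^k$.
\end{lemma}
\begin{proof}
We may assume $k\ge1$. For $y\notin A$,
\[\xi_y=\sum_{\emptyset\ne J\subseteq[t]}c_J\prod_{i\in J}\chi(a_i-y),\qquad\text{where }c_J=\mb{E}_{\sigma\in\Sigma}\prod_{i\in J}\sigma_i.\]
Hence $|\eta_k|\le\sum_H|t_H|$, where $H$ ranges over the bipartite graphs with parts of sizes $t$ and $k$ in which no vertex of the second part is isolated.

Suppose that exactly $w\ge1$ vertices of the first part are non-isolated. There are at most $(t2^k)^w\le D^w$ such graphs, where $D=Lq^{1/4}$. Applying Proposition~\ref{prop:independent} to each part in turn gives $|t_H|\le\varepsilon^{\max(w,k)}$, where $\varepsilon=24L/\sqrt q$. Since $D\varepsilon\le1$,
\[|\eta_k|\le\sum_{w=1}^t(D\varepsilon)^{\max(w,k)}\le(LD\varepsilon)^k\le\theta^k.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typical}(1)]
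Fix a pattern $\sigma$, take $\Sigma=\{\sigma\}$, and write $M=M_\Sigma$. Each $\xi_y$ lies in $\{-1,2^t-1\}$, so
\[\xi_y^2=(2^t-1)+(2^t-2)\xi_y,\]
and both coefficients are nonnegative. Let $e_k(\xi)$ be the average of $\prod_{y\in K}\xi_y$ over the $k$-element subsets $K$ of $\mb{F}_q\setminus A$. Expanding and repeatedly reducing squares gives
\begin{equation}\label{eq:multilinear}
\bigg(\frac M\mu-1\bigg)^{2m}=\bigg(\frac1n\sum_y\xi_y\bigg)^{2m}=\sum_{k=0}^{2m}\gamma_ke_k(\xi),
\end{equation}
with coefficients $\gamma_k\ge0$ that depend only on $n$, $t$, and $m$.

The identity \eqref{eq:multilinear} holds for every vector in $\{-1,2^t-1\}^n$, with $M$ the number of entries equal to $2^t-1$. In particular, it holds for a vector whose entries independently equal $2^t-1$ with probability $(1+\theta)2^{-t}$. Such entries have mean $\theta$. Since $\mb{E}e_k(\xi)=\eta_k$, Lemma~\ref{lem:correlation} yields
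\[\mb{E}\bigg(\frac M\mu-1\bigg)^{2m}\le\sum_{k=0}^{2m}\gamma_k\theta^k=\mb{E}\bigg(\frac B\mu-1\bigg)^{2m},\]
where $B$ is a binomial variable with mean $\nu=(1+\theta)\mu$.

The assumption on $t$ gives $\mu\ge2^{10}L$, so $s=\sqrt{m/\nu}\le1$. Using $z^{2m}\le(2m/(es))^{2m}e^{s|z|}$ and $\mb{E}e^{\pm s(B-\nu)}\le e^{s^2\nu}$, we find
\[\mb{E}(B-\nu)^{2m}\le2(4m\nu/e)^m\le(3m\nu)^m.\]
By Minkowski's inequality and $\nu\le2\mu$,
\[\mb{P}(M=0)\le\mb{E}\bigg(\frac M\mu-1\bigg)^{2m}\le\big(\theta+\sqrt{6m/\mu}\big)^{2m}\le32^{-2m}\le2^{10}q^{-5/4}.\]
A union bound over the $2^t\le q$ patterns shows that all of them occur with probability at least $1-2^{10}q^{-1/4}$. In that case $A$ is shattered.
\end{proof}
Taking $t=\lfloor L-\log L-11\rfloor$ proves Theorem~\ref{thm:vc}.

\subsection{Optimality for typical sets}\label{sub:optimality}
The same correlation estimate shows that slightly larger sets miss many patterns.
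\begin{proof}[Proof of Theorem~\ref{thm:typical}(2)]
No set of size greater than $L$ is shattered, so we may assume $t\le L$. Now $\mu\le L/64$. Let $|\Sigma|\in\{1,2\}$ and $\rho=|\Sigma|2^{-t}$. Then $n\rho\le L/32$, and so $e^{n\rho}\le q^{1/20}$. The indicator that $y$ has its pattern in $\Sigma$ is $\rho(1+\xi_y)$. By Lemma~\ref{lem:correlation}, for $k\le2m$ we have
\[\mb{E}\binom{M_\Sigma}{k}=\binom nk\rho^k\sum_{j=0}^k\binom kj\eta_j=\binom nk\rho^k\big(1+O(L\theta)\big).\]
Apply the Bonferroni inequalities, truncated at $k=2m$, both to $M_\Sigma$ and to a binomial variable with parameters $n$ and $\rho$. This gives
\[\big|\mb{P}(M_\Sigma=0)-(1-\rho)^n\big|=O\bigg(L\theta e^{n\rho}+\Big(\frac{en\rho}{2m}\Big)^{2m}\bigg)=O(Lq^{-3/20}),\]
since $en\rho/(2m)\le1/2$. Hence $\mb{P}(M_\Sigma=0)=(1+o(1))e^{-|\Sigma|\mu}$, uniformly in $\Sigma$.

Let $Z$ be the number of patterns attained by no $y\notin A$. We have shown that
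\[\mb{E}Z=(1+o(1))2^te^{-\mu}\ge q^{9/10},\qquad\mb{E}[Z(Z-1)]=(1+o(1))(\mb{E}Z)^2.\]
By Chebyshev's inequality, $Z>t$ with probability $1-o(1)$. The translates $y+S$ with $y\in A$ supply at most $t$ further subsets of $A$, so in that case $A$ is not shattered.
\end{proof}

\subsection{Induced subgraphs and cliques}\label{sub:induced}
\begin{proof}[Proof of Theorem~\ref{thm:induced}]
For $\mbf{x}\in\Conf_v(\mb{F}_q)$, the indicator of the prescribed signs is
\[2^{-\binom v2}\prod_{i<j}\big(1+\sigma_{ij}\chi(x_i-x_j)\big).\]
Its average is $2^{-\binom v2}(1+\sum_H\pm t_H)$, where $H$ ranges over the nonempty graphs on $[v]$. Group these graphs by their set of non-isolated vertices, and take $C=6C_1+12$. For $u\le v$ we have $2^{5u/6}q^{-1/2}\le L^{-5C/6}$. Theorem~\ref{thm:sum} then gives
\[\sum_H|t_H|\le\sum_{u=2}^v\binom vuu^{C_1u}L^{-Cu/6}\le\sum_{u\ge2}L^{-u}\le\frac1L.\]
Tuples with a repeated coordinate never have the prescribed signs, and $|\Conf_v(\mb{F}_q)|=(1-O(L^2/q))q^v$. The result follows.
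\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clique}]
Let $t=\lfloor\frac35L-C\log L\rfloor-1$ and $k=\lceil0.68L\rceil$. By Theorem~\ref{thm:induced}, the ratio between the numbers of ordered cliques of sizes $t+1$ and $t$ is $(1+o(1))2^{-t}q$. Thus some clique of size $t$ has at least $q^{2/5}$ common neighbors.

Write $h$ for the binary entropy function. The Erd\H{o}s--Szekeres bound \cite{ES35} on Ramsey numbers gives
\[R(k-t,k)\le\binom{2k-t}{k-t}\le2^{(0.76h(2/19)+o(1))L}<q^{2/5},\]
because $0.76h(2/19)<0.37$. The common neighborhood therefore contains a clique of size $k-t$ or an independent set of size $k$. In the first case we extend our clique to one of size $k$. In the second, multiplication by a nonsquare carries the independent set to a clique.
\end{proof}

\end{document}
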